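\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cy}{\mathcal{Y}}
\newcommand{\cz}{\mathcal{Z}}
\newcommand{\cf}{\mathcal{F}}

\begin{document}
\title{Lipschitz Embeddings of Random Fields on Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask on which groups an i.i.d.\ Bernoulli field has an injective Lipschitz embedding into an independent one. For infinite groups modelled on one of Thurston's eight geometries, we show that this happens exactly when the growth is polynomial. In the other cases there is not even a bounded-to-one Lipschitz map between the two sets of ones. The same holds for lamplighter groups, solvable Baumslag--Solitar groups, products of a non-elementary hyperbolic group with $\Z$, and real hyperbolic spaces of dimension at least three. For these groups, some of them amenable, this answers Ab\'ert's question on quasi-isometries of random subsets.
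\end{abstract}

\section{Introduction}\label{s:intro}

Basu and Sly \cite{BS} for $\Z$, and Basu, Sidoravicius and Sly \cite{BSS} for Euclidean lattices of higher dimension, showed that a random field can be placed inside an independent copy with bounded stretching. We study how this depends on the geometry of the underlying graph.

Let $G$ be an infinite finitely generated group with a word metric. Let $\X=\{X_g\}_{g\in G}$ and $\Y=\{Y_g\}_{g\in G}$ be independent fields of i.i.d.\ Bernoulli variables, with any parameters $p_1,p_2\in(0,1)$. We write $\X\hookrightarrow_M\Y$ if there is an injective $M$-Lipschitz map $\phi:G\to G$ with $X_g=Y_{\phi(g)}$ for all $g$. Our first result covers the infinite fundamental groups of closed geometric $3$-manifolds.

\begin{maintheorem}\label{t:main}
Let $G$ be quasi-isometric to one of the eight Thurston geometries.
\begin{enumerate}
\item[\rm i.] If $G$ has polynomial growth (the geometries $S^2\times\R$, $\R^3$, $\mathrm{Nil}$), then there is $M$ such that $\X\hookrightarrow_M\Y$ almost surely.
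\item[\rm ii.] If $G$ has exponential growth (the geometries $\mathrm{Sol}$, $\HH^2\times\R$, $\widetilde{\mathrm{SL}}_2(\R)$, $\HH^3$), then almost surely $\X\hookrightarrow_M\Y$ fails for every $M$.
\end{enumerate}
\end{maintheorem}

Each half is a case of a more general theorem.

\begin{maintheorem}\label{t:yes}
Suppose that $G$ has a finite index subgroup $\Gamma$ which is a lattice in a Carnot group and is mapped into itself by all the dilations $\delta_L$, $L\in\N$. Then there is $M$ such that $\X\hookrightarrow_M\Y$ almost surely.
\end{maintheorem}

As in \cite{BST}, a map is called {\bf regular} if it is Lipschitz and its fibres have bounded size. Subsets of $G$ carry the restriction of the word metric.

\begin{maintheorem}\label{t:no}
Suppose that $G$ is quasi-isometric to one of the following:
\begin{enumerate}
\item[\rm (a)] $\mathrm{Sol}$, the Baumslag--Solitar group $BS(1,b)$, or the lamplighter group $(\Z/b\Z)\wr\Z$, with $b\geq2$;
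\item[\rm (b)] $H\times\Z$, with $H$ a non-elementary hyperbolic group;
\item[\rm (c)] $\HH^n$, with $n\geq3$.
\end{enumerate}
Then almost surely there is no regular map from $\{g:X_g=1\}$ to $\{g:Y_g=1\}$.
\end{maintheorem}

Theorem \ref{t:main} follows. By the theorems of Gromov \cite{Gr} and Pansu \cite{Pa}, a group as in part i.\ contains $\Z$, $\Z^3$ or the integer Heisenberg group with finite index. For part ii., recall that $\widetilde{\mathrm{SL}}_2(\R)$ and $\HH^2\times\R$ are both quasi-isometric to the product of a surface group with $\Z$.

A quasi-isometric embedding of one subset of $G$ into another is regular. So for the groups of Theorem \ref{t:no}, two independent Bernoulli subsets are almost surely not quasi-isometric. These groups also have no Lipschitz injection into their own site percolation, however close to $1$ its parameter is.

\subsection{Related Works}

The embedding problem on $\Z$ was posed by Grimmett, Liggett and Richthammer \cite{GLR} and solved in \cite{BS} and by G\'acs \cite{Ga}. The paper \cite{BSS} treats $\Z^d$, with the proof written for $d=2$. Grimmett and Holroyd \cite{GH} showed that $\Z^d$ has no Lipschitz injection into its own site percolation, and asked which graphs have one.

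Ab\'ert \cite{Ab} asked whether two independent random subsets of $\Z$, or of other Cayley graphs, are quasi-isometric; see Peled \cite{Pe} for the history. The answer is positive for $\Z$ \cite{BS}. The closest predecessor of Theorem \ref{t:no} is due to Li, Yu and Zheng \cite{LYZ}, who gave a negative answer for a product of two regular trees. They deduce from higher rank rigidity that there are few quasi-isometric embeddings, and then show that none of them avoids the holes of the target. Our last step follows the same principle. To our knowledge, the groups in (a) are the first amenable groups for which the answer is shown to be negative.

The quasi-isometries of the groups in (a) were described by Farb and Mosher \cite{FM} and by Eskin, Fisher and Whyte \cite{EFW}, and quasi-isometric rigidity of the class of virtually polycyclic groups is the subject of the recent preprint \cite{OAI}. These results do not apply to our maps. A regular map may fold the space and shrink distances by unbounded factors, and ours are defined only on a set with arbitrarily large holes. We therefore prove the rigidity we need directly.

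We do not obtain a criterion for all groups. In particular we do not treat general polycyclic groups, or nilpotent groups without dilations.

\subsection{Outline of the proof}

The proof of Theorem \ref{t:yes} is multi-scale, and takes two ideas from \cite{BS,BSS}. A bad block is measured only by the probability that a random partner accepts it, and a good block must offer a partner to every mildly bad pattern. The construction in \cite{BSS} moves blocks in all directions, which cannot be done in a general nilpotent group. We move points only along one central direction. To compensate, the blocks at each level are deterministic but interlaced, so that any small pattern can be slid into a single block. This also keeps the blocks exactly independent, and leaves two recursive estimates to prove.

For Theorem \ref{t:no}, note that the set $\{Y=1\}$ has holes of any fixed radius $D$ with positive density. A prescribed set of $N$ separated points thus lies within distance $D$ of it with probability at most $e^{-\delta N}$. We show that the image of any regular map comes within $D$ of every point of such a set, taken from a list of at most $e^{\delta N/2}$ sets that does not depend on $\Y$. It would not be enough to control the map at most points, because holes are rare and could all lie where the control fails. The exceptional set must itself have a short description.

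In case (a) the main step is Proposition \ref{p:pin}. It says that two regular maps which agree on a very sparse net are uniformly close at every point where \emph{just one of them} behaves typically. The proof combines coarse differentiation, an idea from \cite{EFW}, with a count of the points available to a branching family of lines. Typical behaviour comes from averaging over F{\o}lner sets, in the spirit of Shalom \cite{Sh}. In cases (b) and (c) we locate the image of a point from the boundary values of the map along random rays. In (b) this shows that lines $\{x\}\times\Z$ are mapped near such lines. In (c) we differentiate the boundary map, as in Mostow's rigidity theorem \cite{Mo}.

\subsection*{Organization of the paper}

Section \ref{s:structure} sets up the blocks. Section \ref{s:rec} states the recursive estimates and derives Theorem \ref{t:yes} from them, and Section \ref{s:tail} proves them. The remaining sections are independent of these three. Section \ref{s:holes} reduces Theorem \ref{t:no} to a counting problem, which is solved in Section \ref{s:sol} for case (a) and in Section \ref{s:hyp} for cases (b) and (c).

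\section{The Multi-scale Structure}\label{s:structure}

\subsection{Parameters}

Let the Carnot group of Theorem \ref{t:yes} have step $s$ and homogeneous dimension $Q$, so that $\delta_L\Gamma$ has index $L^Q$ in $\Gamma$. Let $d$ be a Carnot--Carath\'eodory metric in which distinct points of $\Gamma$ are at distance at least $1$. On $\Gamma$ it is bi-Lipschitz to a word metric, and $\delta_L$ multiplies it by $L$. Fix $z\in\Gamma\setminus\{1\}$ in the top layer. It is central, and $\delta_Lz=z^{L^s}$. Choose $R\geq d(1,z)$ so that $\Gamma$ is $R$-dense. Then
\begin{equation}\label{e:z}
|n|^{1/s}\leq d(1,z^n)\leq R|n|.
\end{equation}
Let $k_0$ bound the number of points of $\Gamma$ in a ball of radius $100R$, and set
\begin{gather*}
A=2Q+k_0+2,\qquad B=s(A+2s+1)+2,\qquad \alpha=2(B+2s+1),\\
\gamma=\alpha Q+1,\qquad m=\alpha\gamma+1,\qquad K=(k_0+1)m,\qquad c_0=5^{-K}/2.
\end{gather*}
Take $L_0$ large in terms of these, and put $L_j=L_0^{\alpha^j}$. In Sections \ref{s:structure}--\ref{s:tail}, constants $C$ do not depend on $L_0$ or $j$. When passing from level $j$ to level $j+1$ we write $\lambda=L_j$ and $L=L_{j+1}$.

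At each level, each of the two fields gives every site $g\in\Gamma$ a {\bf state}. The states of one field at one level are i.i.d. A state is good or bad, and a bad state has a {\bf weight} $w\in(0,1]$. For a set $Z$ of bad sites, $w(Z)$ is the product of their weights.

\subsection{Blocks at level $0$}

Let $M_0$ be a large integer, chosen after $L_0$. Take finite sets $\Phi,\Phi'$ such that the $\X$-blocks $g\Phi$, $g\in\Gamma$, partition $G$, and so do the $\Y$-blocks $\delta_{M_0}(g)\Phi'$. The $\X$-state of $g$ is the set of values that $\X$ takes on its block. It is always good. The $\Y$-state of $g$ is the set of values that $\Y$ takes at least $2|\Phi|$ times on its block, which is nonempty. It is good if it equals $\{0,1\}$. Otherwise it is bad, with weight $\min(p_1,1-p_1)^{|\Phi|}$.

\subsection{Tiles}

\begin{lemma}\label{l:tile}
There is a set $T\subseteq\Gamma\cap B(1,3RL)$ whose translates $T_g=\delta_L(g)T$, $g\in\Gamma$, partition $\Gamma$, and which has the following property. If $S\subseteq\Gamma\cap B(1,2RL)$ has at most $k_0^2K$ points and diameter at most $L/2$, then for at least $\lambda^{A-1}$ integers $n\in[1,\lambda^A]$ the sets $Sz^n$ are pairwise disjoint and contained in $T$.
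\end{lemma}

\begin{proof}
From each orbit of $\delta_L\Gamma$ in $\Gamma$ choose a uniform point in $B(1,3RL)$, independently, and let $T$ be the set of chosen points. Each point of that ball is chosen with probability at least $1/k_0$. The sets $S$ and $Sz^n$ meet for at most $|S|^2$ values of $n$, so $\lambda^A/C$ of the translates $Sz^n$, $1\leq n\leq\lambda^A$, are disjoint. Their union lies in the ball and has diameter less than $L$, so its points belong to different orbits. Hence these translates lie in $T$ independently, each with probability at least $1/C$. By the Chernoff bound the property fails for $S$ with probability at most $e^{-\lambda^A/C}$, and there are at most $L^C$ sets $S$.
\end{proof}

We call $T_g$ the {\bf tile} of $g$. The state of $g$ at level $j+1$ is the list of the $L^Q$ states of level $j$ in its tile. There are at most $4^{\lambda^{2Q}}$ possible states at level $j$.

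\subsection{Links and Cures}

A {\bf link} is a pair $(x,y)\in\Gamma^2$ with $x=yz^n$ for an integer $n$, its {\bf offset}. We regard $x$ as a site of $\X$ and $y$ as a site of $\Y$, and call them the $\X$-end and the $\Y$-end. A link is bad if one of its ends is bad. A set of links at level $j$ is {\bf flat} if any two members, with offsets $n,n'$ and $\Y$-ends $y,y'$, satisfy
\[
|n-n'|\leq L_j^{-2s}\,d(y,y').
\]
We split any set of links at level $j$ into {\bf clusters} by joining two links whose $\Y$-ends are within distance $\sqrt L$.

\begin{definition}[Valid links]\label{d:valid}
A link at level $0$ is valid if the state of its $\X$-end is contained in the state of its $\Y$-end. Suppose that validity is defined at level $j$. A {\bf repair} of a finite cluster $\cz$ is a flat set of valid links such that
\begin{enumerate}
\item[\rm i.] every bad end of a member of $\cz$ is an end of a member of the repair;
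\item[\rm ii.] every member of the repair shares an end with a member of $\cz$ whose offset differs from its own by at most $\lambda^B$.
\end{enumerate}
Given a link $(x,y)$ at level $j+1$ with offset $n$, form the clusters of the bad links of level $j$ with offset $L^sn$. The link $(x,y)$ is valid if each such cluster having a $\Y$-end within $4RL$ of $\delta_Ly$ is finite and has a repair.
\end{definition}

Validity is preserved if both fields and the link are translated by an element of $\Gamma$, or if one field and the corresponding end are translated by a power of $z$.

The {\bf components} of a field at level $j$ are obtained by joining its bad sites at distance at most $40R$. Write $Z^+$ for the $20R$-neighbourhood of $Z$ in $\Gamma$. Distinct components have disjoint neighbourhoods.

\begin{definition}[Cures]
Fix a configuration of one field, called the first, and a finite component $W$ of it. A cure for $W$ is a set of configurations of the second field on $W^+$, each of which guarantees that all bad links $(g,g)$ with $g\in W^+$ are valid.
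\end{definition}

The induction will supply a cure for each $W$. It will depend only on $W$ and on the first field on $W^+$, equivariantly under translations. If $Z$ is a finite union of components, we say that $Z$ is {\bf cured at shift $n$} if the second field, read at the sites $gz^n$ for $g\in Z^+$, lies in the cures of all these components. Then every bad link that joins some $g\in Z^+$ in the first field to $gz^n$ in the second is valid.

\subsection{Good Blocks}

A union $Z$ of components at level $j$ is {\bf light} if it has at most $k_0K$ sites, has diameter at most $L/4$, and satisfies $w(Z)\geq\lambda^{-k_0}$.

\begin{definition}[Good blocks]
Consider the tile $T_g$ in one field, and let $\pi(g)$ be the product of the weights of its bad sites. The tile is {\bf crowded} if it has more than $K$ bad sites. It is {\bf rich} if, for every configuration of the other field and every light set $Z$ of that configuration with $Z^+\subseteq B(\delta_Lg,2RL)$, there is $n\in[1,\lambda^A]$ such that $Z^+z^n\subseteq T_g$ and $Z$ is cured at shift $n$.

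The site $g$ and its tile are good at level $j+1$ if the tile is rich, is not crowded, and has $\pi(g)\geq1/\lambda$. Otherwise they are bad, and
\[
w(g)=\begin{cases}c_0\lambda^{-k_0}\pi(g)&\text{if $T_g$ is crowded,}\\ c_0\min(1,\lambda\pi(g))&\text{if not.}\end{cases}
\]
\end{definition}

These notions depend only on the contents of the tile. Richness plays the role of the airport condition of \cite{BSS}.

\begin{observation}\label{o:chain}
A ball of radius $L$ meets at most $k_0$ tiles. Hence a $\sqrt L$-connected set of bad sites that lie in uncrowded tiles has at most $k_0K$ sites and meets at most $k_0$ tiles. Also, a union of components that has diameter at most $L/4$ and lies in good tiles is light.
\end{observation}

\section{Recursive Estimates}\label{s:rec}

We prove two estimates at each level $j$, for both fields.
\begin{itemize}
\item {\bf Tail Estimate:} The state of a site satisfies
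\begin{equation}\label{e:tail}
\E[w^{-m};\ \text{bad}]\leq L_j^{-\gamma}.
\end{equation}
\item {\bf Cure Estimate:} Every finite component $W$ has a cure $\mathcal E_W$, local and equivariant as described above, with
\begin{equation}\label{e:cure}
\P[\mathcal E_W]\geq w(W).
\end{equation}
\end{itemize}
At level $0$, \eqref{e:tail} holds once $M_0$ is large. For \eqref{e:cure}, ask that $\X$ be constant on the block of each $g\in W$, with the value in the $\Y$-state of $g$.

\begin{theorem}[Recursive Theorem]\label{t:rec}
For large $L_0$, if \eqref{e:tail} and \eqref{e:cure} hold at level $j$, then they hold at level $j+1$.
\end{theorem}

We prove this in Section \ref{s:tail}, after showing how it is used.

\subsection{Proof of Theorem \ref{t:yes}}

A {\bf solution} at level $j$ is a set of valid links which has every bad site of either field as an end, and which together with the link $(1,1)$ is flat.

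\begin{proposition}\label{p:descent}
Suppose that there is a solution at level $j+1$, and that no bad site of level $j$ lies within distance $L$ of $1$. Then there is a solution at level $j$.
\end{proposition}

\begin{proof}
Set $u(1)=0$. For each link $(x,y)$ of the given solution, with offset $n$, set $u=L^sn$ on $B(\delta_Ly,40RL)$. By flatness $u$ is well defined and $2L^{-2}$-Lipschitz. Extend it to a real function on $\Gamma$ with the same constant.

Call $(yz^n,y)$ a \emph{base link} if $|n-u(y)|\leq2/3$. For fixed $x$ the function $n\mapsto n-u(xz^{-n})$ has increments close to $1$. So every site of either field is an end of one or two base links. The same monotonicity gives the following fact.

\smallskip\noindent
$(*)$ Let $(x,y)$ belong to the given solution and have offset $n$. A link with $\X$-end within $30RL$ of $\delta_Lx$, or with $\Y$-end within $30RL$ of $\delta_Ly$, is a base link if and only if its offset is $L^sn$.

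\smallskip
Say that a base link is \emph{attached} to $(x,y)$ if its $\Y$-end is within $4RL$ of $\delta_Ly$. By $(*)$ this is equivalent to the same condition on the $\X$-ends. In particular, the ends of an unattached base link lie in good tiles. By the first sentence of Observation \ref{o:chain}, a $\sqrt L$-connected set of unattached bad base links has at most $4k_0K$ members. We show that every cluster $\cz$ of bad base links has a repair.

{\bf Case 1:} Some member of $\cz$ is attached to a link $(x,y)$ with offset $n$. Walk through $\cz$ from this member. A stretch of unattached members has diameter less than $L$. So by $(*)$ and induction, every member has offset $L^sn$ and has its $\Y$-end within $5RL$ of $\delta_Ly'$ for some link $(x',y')$ of the solution with offset $n$. Again by $(*)$, $\cz$ is one of the clusters in the definition of validity of $(x,y)$, and so it has a repair.

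{\bf Case 2:} No member of $\cz$ is attached. The sets $Z_X$ and $Z_Y$ of its bad $\X$-ends and bad $\Y$-ends are then light, and its offsets are within $2$ of one another. By \eqref{e:z}, at most $C\lambda^{s(A+2s+1)}$ integers $n$ violate
\[
d(Z_Yz^n,Z_X)\geq\lambda^{A+2s+1}.
\]
Choose $n$ satisfying this within $\lambda^{B-1}$ of the offsets of $\cz$. The set $Z_Y^+z^n$ lies in some ball $B(\delta_Lg,2RL)$. The $\X$-tile of $g$ is good, since otherwise a member of $\cz$ would be attached. By its richness there is $n_Y$ with $|n_Y-n|\leq\lambda^A$ such that the links $(yz^{n_Y},y)$, $y\in Z_Y$, are valid. In the same way there is $n_X$ with $|n_X-n|\leq\lambda^A$ such that the links $(x,xz^{-n_X})$, $x\in Z_X$, are valid. By the choice of $n$ the two families together are flat, so they form a repair.

Take the union of the repairs. Let two bad base links in different clusters have $\Y$-ends at distance $\Delta>\sqrt L=\lambda^{B+2s+1}$. Links that replace them have offsets differing by at most $2\lambda^B+2+2\Delta L^{-2}$, and $\Y$-ends at distance at least $\Delta-2R\lambda^B$. Hence the union is flat. The same computation applies to the base link $(1,1)$, because every bad base link has its $\Y$-end at distance at least $L/2$ from $1$.
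\end{proof}

\begin{proof}[Proof of Theorem \ref{t:yes}]
By ergodicity it is enough to obtain an embedding with positive probability. By \eqref{e:tail}, with probability at least $1-\sum_jC/L_j>0$ there is, for every $j$, no bad site of level $j$ within $L_{j+1}$ of $1$. Assume that this holds.

Fix $J$, and replace every bad state of level $J$ by a good one. By downward induction, the states in $B(1,L_{J+1})$ are unchanged at all levels $j\leq J$. The empty set is now a solution at level $J$, so Proposition \ref{p:descent} gives a solution at level $0$.

Extend its offsets, viewed as a function of the $\Y$-end, to an $L_0^{-2s}$-Lipschitz function $u$ with $u(1)=0$, and define base links as before. For each $x\in\Gamma$ choose a base link $(x,y(x))$, with $y(1)=1$. This link is valid: either $y(x)$ is good, or the link belongs to the solution. The map $x\mapsto y(x)$ is at most two-to-one, and $d(y(x),y(x'))\leq2d(x,x')+3R$.

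Wherever the states are unchanged, we can therefore send the $\X$-block of $x$ into the $\Y$-block of $y(x)$, preserving values, so that the resulting map is injective. Its Lipschitz constant is bounded by a deterministic $M$, and its domain exhausts $G$ as $J\to\infty$. A diagonal argument gives $\X\hookrightarrow_M\Y$.
\end{proof}

\section{Tail and Cure Estimates}\label{s:tail}

We now prove Theorem \ref{t:rec}, assuming both estimates at level $j$. By \eqref{e:cure}, a finite union $Z$ of components is cured at a given shift with probability at least $w(Z)$. These events are independent for shifts $n$ whose {\bf zones} $Z^+z^n$ are disjoint.

\begin{lemma}\label{l:rich}
A tile fails to be rich with probability at most $e^{-\lambda}$.
\end{lemma}

\begin{proof}
There are at most $\exp(C\lambda^{2Q})$ choices for the light set $Z$ and the states on $Z^+$. By Lemma \ref{l:tile}, each choice has $\lambda^{A-1}$ disjoint zones inside the tile. All of them fail with probability at most $\exp(-\lambda^{A-1-k_0})=\exp(-\lambda^{2Q+1})$.
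\end{proof}

\begin{lemma}
Estimate \eqref{e:tail} holds at level $j+1$.
\end{lemma}

\begin{proof}
Let $\mu=\E[w^{-m};\text{bad}]$ at level $j$, so that $L^Q\mu\leq1/\lambda$. By independence,
\[
\E[\pi^{-m}]\leq(1+\mu)^{L^Q}\leq2,\qquad \E[\pi^{-m};\text{crowded}]\leq\sum_{k>K}(L^Q\mu)^k\leq\lambda^{-K}.
\]
A bad tile is crowded, or is uncrowded with $\pi<1/\lambda$, or else has weight $c_0$ and is not rich. At level $j+1$ the left side of \eqref{e:tail} is thus at most
\[
c_0^{-m}\bigl(\lambda^{k_0m-K}+2\lambda^{-m}+e^{-\lambda}\bigr)\leq C\lambda^{-\alpha\gamma-1}\leq L^{-\gamma}.\qedhere
\]
\end{proof}

\begin{proposition}
Estimate \eqref{e:cure} holds at level $j+1$.
\end{proposition}

\begin{proof}
Let $W$ be a finite component of the first field at level $j+1$. Let $U(t)$ be the set of sites of level $j$ within $tRL$ of $\delta_LW$. Split the bad sites of the first field at level $j$ into $\sqrt L$-connected \emph{clumps}, and consider only the clumps that meet $U(13)$.

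Every bad tile of the first field that meets $U(15)$ belongs to $W$. So by Observation \ref{o:chain} there are two kinds of clumps. A \emph{core} clump meets a tile of $W$ and lies in $U(4)$. Any other clump is light and lies in $U(14)$. We use shifts in $[0,\lambda^A]$, so zones of different clumps are disjoint. Write $\pi_Z(g)=w(Z\cap T_g)$. We impose three kinds of conditions on the second field.

{\bf Step 1: Core clumps that meet no crowded tile.} Such a clump $Z$ has at most $k_0K$ sites, in at most $k_0$ tiles. Choose $N=\lambda^{k_0}$ shifts with disjoint zones. We require that $Z$ be cured at one of them, and that the other $N-1$ zones contain only good sites.

Let $q\geq w(Z)$ be the probability of a cure at one shift. A zone contains a bad site with probability $\epsilon\leq C\lambda^{-\gamma}$, so $N\epsilon\leq1/100$. Summing over the first successful shift, our requirement has probability at least
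\[
\sum_{i\leq\min(N,\lceil1/(2q)\rceil)}q\bigl(1-(i-1)q-N\epsilon\bigr)(1-N\epsilon)\ \geq\ \tfrac15\min(1,Nq)\ \geq\ \tfrac15\prod_g\min(1,\lambda\pi_Z(g)).
\]
There are at most $K|W|$ clumps of this kind.

{\bf Step 2: Core clumps that meet a crowded tile.} We require that such a clump $Z$ be cured at shift $0$. This has probability at least $\prod_g\pi_Z(g)$.

Multiply the bounds of Steps 1 and 2 and collect the factors of each tile. For $a,a'\leq1$ we have $\min(1,\lambda a)\min(1,\lambda a')\geq\min(1,\lambda aa')$. So an uncrowded tile contributes at least $\min(1,\lambda\pi(g))$, which is $1$ for a good tile, except that it may lose a factor $\lambda$ if it meets a clump of Step 2. In that case, by Observation \ref{o:chain}, $g$ is within $7R$ of a site of $W$ with a crowded tile. At most $k_0$ such losses are charged to each crowded tile, which itself contributes $\pi(g)$. Hence the conditions of Steps 1 and 2 hold with probability at least $2^{|W|}w(W)$.

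{\bf Step 3: The surroundings.} The zones used so far lie in $U(5)$, and thus in tiles $T_g$ with $d(g,W)\leq8R$. We require that
\begin{enumerate}
\item[\rm i.] for each $g\in W^+$, the second field has no bad site in $T_g$ outside these zones;
\item[\rm ii.] for each $g\in W^+$ with $d(g,W)>8R$, the tile $T_g$ is rich in the second field;
\item[\rm iii.] each of the remaining, light, clumps is cured at some shift in $[1,\lambda^A]$.
\end{enumerate}
These are at most $C|W|$ conditions, jointly independent of Steps 1 and 2. Each fails with probability at most $1/\lambda$: use \eqref{e:tail} for i., Lemma \ref{l:rich} for ii., and $\lambda^{A-1}$ disjoint zones for iii. Each shares variables with at most $C$ others. By the Lov\'asz local lemma \cite{AS} they all hold with probability at least $(1-C/\lambda)^{C|W|}\geq2^{-|W|}$.

Let $\mathcal E_W$ be the event that all the conditions hold. It has probability at least $w(W)$ and involves both fields only on $W^+$. All choices can be made equivariantly. It remains to see that it is a cure.

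On $\mathcal E_W$, a site $g\in W^+$ that is bad in either field has $d(g,W)\leq8R$. Consider a cluster of bad links with offset $0$ that comes within $4RL$ of $\delta_Lg$, so that it meets $U(12)$. In $U(17)$, the second field has bad sites only in the successful zones of core clumps. The cluster therefore consists of some of our clumps, together with the bad sites in their successful zones.

For each of these clumps $Z$, with successful shift $n$, take the bad links joining $h\in Z^+$ in the first field to $hz^n$ in the second. They are valid. Links from the same clump have the same offset. Links from different clumps have offsets of size at most $\lambda^A$ and $\Y$-ends at least $\sqrt L/2$ apart. So these links form a repair, and $(g,g)$ is valid.
\end{proof}

This completes the proof of Theorem \ref{t:rec}, and hence of Theorem \ref{t:yes}.

\section{Regular Maps and Holes}\label{s:holes}

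We turn to Theorem \ref{t:no}. The notation of Sections \ref{s:structure}--\ref{s:tail} is no longer in force. In each case we work in a model space $\cs$ with base point $o$, in which a ball of radius $t\geq1$ is covered by $e^{Ct}$ unit balls. For a finite set $A\subseteq\cs$, let $N(A)$ be the least number of unit balls that cover it.

Fix a quasi-isometry $\iota:G\to\cs$, and put
\[
\cy=\iota\{g:Y_g=1\},\qquad r(p)=1+d(p,\iota\{g:X_g=1\}).
\]
The function $r$ is $1$-Lipschitz. Since $G$ has exponential growth, there is $c>0$ with
\begin{equation}\label{e:r}
\P[r(p)>t]\leq C\exp(-e^{ct})\qquad\text{for all }p\in\cs,\ t\geq1.
\end{equation}

\begin{definition}[$M$-regular maps]
Given $\X$, a map $F:\cs\to\cs$ is $M$-regular if $d(o,Fo)\leq M$ and
\begin{enumerate}
\item[\rm (R1)] $d(Fp,Fp')\leq M(d(p,p')+r(p)+r(p'))$ for all $p,p'$;
\item[\rm (R2)] for all $w\in\cs$ and $t\geq1$, the set $\{p:d(Fp,w)\leq1,\ r(p)\leq t\}$ is covered by $M$ balls of radius $t$.
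\end{enumerate}
\end{definition}

If $\phi$ is a regular map as in Theorem \ref{t:no}, let $F(p)=\iota\phi(g)$, where $\iota(g)$ is nearest to $p$ subject to $X_g=1$. Then $F$ is $M$-regular for some integer $M$. So it suffices to show that almost surely no $M$-regular map takes all its values in $\cy$.

\begin{lemma}\label{l:holes}
For $D\geq1$ let $\delta(D)=\exp(-e^{CD})$, with $C$ large. Fix $\X$ and numbers $N_n$ with $\liminf N_n/n>0$. Let $\cf_n$ be families of finite sets, not depending on $\Y$, such that for large $n$
\[
N(A)\geq N_n\ \text{ for all }A\in\cf_n,\qquad \log|\cf_n|\leq\delta(D)N_n/2.
\]
Then almost surely, for all large $n$, no member of $\cf_n$ lies in the $D$-neighbourhood of $\cy$.
\end{lemma}

\begin{proof}
A set $A$ contains $e^{-C'D}N(A)$ points whose $D$-balls are disjoint. These balls miss $\cy$ independently, each with probability at least $\exp(-e^{C'D})$. So $A$ lies in the $D$-neighbourhood of $\cy$ with probability at most $e^{-\delta(D)N(A)}$. Apply the Borel--Cantelli lemma.
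\end{proof}

The sequences $(\cf_n)$ constructed below depend on $\X$ and on finitely many parameters, each from a countable set. Almost surely the conclusion of Lemma \ref{l:holes} holds for all those that satisfy its hypotheses. We may therefore choose the parameters after seeing $F$.

\section{Estimates for Solvable Groups}\label{s:sol}

\subsection{Cells and Lines}

Fix an integer $b\geq2$. Let each of $K_1,K_2$ be either $\R$ or the space of $b$-adic numbers, in which a ball of diameter $b^t$ splits into $b$ balls of diameter $b^{t-1}$. Let $\cs=K_1\times K_2\times\Z$, with the graph metric in which $(x,y,t)$ and $(x',y',t')$ are adjacent when
\[
|t-t'|\leq1,\qquad|x-x'|\leq b^{-\min(t,t')},\qquad|y-y'|\leq b^{\max(t,t')}.
\]
These are the usual horocyclic models; see \cite{FM,EFW}. With two, one or no real factors, $\cs$ is quasi-isometric to $\mathrm{Sol}$, $BS(1,b)$ or $(\Z/b\Z)\wr\Z$ respectively. Its isometry group is transitive. Points at distance at most $k$ satisfy
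\begin{equation}\label{e:coord}
|t-t'|\leq k,\qquad|x-x'|\leq b^{-t+k+1},\qquad|y-y'|\leq b^{t+k+1},
\end{equation}
and conversely \eqref{e:coord} bounds the distance in terms of $k$.

A {\bf cell} of depth $t$ is a set $I\times J\times\{t\}$, where $I$ and $J$ are standard $b$-adic intervals or balls of diameters $b^{-t}$ and $b^t$. Cells have diameter $1$, and a unit ball meets boundedly many of them. We identify each cell with one of its points.

A {\bf line} is a sequence of cells $(p_j)_{j\in\Z}$ in which each step raises the depth by one, replaces $I$ by one of its $b$ children, and replaces $J$ by its parent. Consecutive cells are adjacent. A random line through $p_0$ makes independent uniform choices among the $b$ possibilities at each forward step and at each backward step. Given a map $F$ and a line, we write
\[
F(p_j)=(\xi_j,\eta_j,\sigma_j).
\]

Let $Q_n$ be the set of cells with $0\leq t\leq n$, $I\subseteq I_0$ and $J\subseteq J_n$. Here $I_0$ and $J_n$ contain the coordinates of $o$ and have diameters $1$ and $b^n$. There are $b^n$ such cells at each depth, and steps of random lines carry the uniform law on one depth to the uniform law on the next.

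\begin{definition}[Steady cells]
Fix $c\in(0,1)$, $\rho\geq1$, a sign $\pm$ and $L\in\N$. A line is steady for $F$ if
\[
r(p_j)\leq\rho+\log(1+|j|)\quad\text{and}\quad\pm\operatorname{sign}(j)(\sigma_j-\sigma_0)\geq4c|j|-\rho\qquad\text{for all }|j|\leq L.
\]
A cell is steady for $F$ if a random line through it is steady with probability at least $1/5$.
\end{definition}

\begin{lemma}\label{l:steady}
For almost every $\X$ and every $M$-regular $F$, there are a rational $c$, an integer $\rho$, a sign, and a sequence of values $n\to\infty$ with the following property. For each $L$ and all large $n$ in the sequence, at least $|Q_n|/5$ cells of $Q_n$ are steady for $F$ and have depth in $[L,n-L]$.
\end{lemma}

\begin{proof}
By \eqref{e:r} and Fatou's lemma, almost surely the average of $e^{2r}$ over $Q_n$ is at most some finite $C_\X$ along a subsequence. Take a random line through a uniform cell of $Q_n$. For fixed $j$, along this subsequence,
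\begin{equation}\label{e:rline}
\P[r(p_j)>t]\leq C_\X e^{-2t}+O(|j|/n).
\end{equation}
By (R1) and \eqref{e:rline}, along a further subsequence the integer sequence $(\sigma_{j+1}-\sigma_j)_{j\in\Z}$ converges in law to a stationary integrable sequence. In the limit, Birkhoff's theorem shows that $(\sigma_j-\sigma_0)/j$ tends to the same random number $v$ as $j\to\infty$ and as $j\to-\infty$.

We claim that $v\neq0$ almost surely. Fix a small $\epsilon>0$ and a large $k$. Suppose that $|\sigma_j-\sigma_0|\leq\epsilon k$ and $r(p_j)\leq\epsilon k$ for $0\leq j\leq k$. Summing \eqref{e:coord} over the steps confines $F(p_k)$ to $b^{C\epsilon k}$ cells determined by $p_0$. By (R2), $p_k$ is then confined to $b^{C\epsilon k}$ of its $b^k$ equally likely values, where $C$ does not depend on $\epsilon$. With \eqref{e:rline} this gives, for the limit sequence,
\[
\P\Bigl[\max_{0\leq j\leq k}|\sigma_j-\sigma_0|\leq\epsilon k\Bigr]\leq b^{(C\epsilon-1)k}+(k+1)C_\X e^{-2\epsilon k}.
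\]
The right side tends to $0$ as $k\to\infty$, and the claim follows.

So $v$ has one of the two signs with probability at least $1/2$. Take $c$ small and then $\rho$ large, and use \eqref{e:rline} again. For each $L$ and all large $n$ in the subsequence, the random line is then steady with probability at least $2/5$. Hence at least a quarter of the cells of $Q_n$ are steady, and the restriction on the depth removes a fraction $O(L/n)$.
\end{proof}

\subsection{Two Maps that Agree Far Away}

We need the following form of coarse differentiation. It finds a long stretch on which a sequence never rises far above its final value, and after which it never falls below that value.

\begin{lemma}\label{l:diff}
Given $M,c>0$ there are $\theta>0$ and $\ell_0$ with the following property. Let $\ell_0\leq\ell\leq N$, and let $s_0=0,s_1,\dots,s_N$ satisfy $s_j\geq2cj$ for all $j$, and $|s_j-s_i|\leq M|j-i|+\sqrt\ell$ for $i,j\leq\ell$. Then there are $0\leq j_1<j_2\leq\ell$ such that $t=j_2-j_1\geq\theta\ell$ and
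\[
s_j\leq s_{j_2}+t/2\quad(j_1\leq j\leq j_2),\qquad s_j\geq s_{j_2}+c(j-j_2)\quad(j_2\leq j\leq N).
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\theta\to0$ and $\ell\to\infty$. Put $g_j=s_j-cj$ and $g^*_j=\min_{i\geq j}g_i$. The second conclusion says that $g_{j_2}=g^*_{j_2}$, and this holds whenever $g^*_{j_2+1}>g^*_{j_2}$.

Rescale both axes by $\ell$. Along a subsequence, $g$ and $g^*$ converge uniformly on $[0,1]$ to Lipschitz functions $g\geq g^*$ with $g^*(0)=0$ and $g^*(1)\geq c$. Choose $\tau\in(0,1)$ at which both are differentiable and $(g^*)'(\tau)>0$. Then there are indices $j_2$ with $j_2/\ell\to\tau$ and $g_{j_2}=g^*_{j_2}$. Hence $g(\tau)=g^*(\tau)$, and so $g'(\tau)=(g^*)'(\tau)>0$. Therefore $g\leq g(\tau)$ on $[\tau-2\theta_0,\tau]$ for some $\theta_0>0$. For large $\ell$, the choice $j_1=j_2-\lceil\theta_0\ell\rceil$ satisfies the first conclusion as well, a contradiction.
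\end{proof}

The next proposition is the key estimate. Only $F'$ is assumed to be steady, and $D$ does not depend on $L$.

\begin{proposition}\label{p:pin}
Given $M,c,\rho$ there is $D$ such that the following holds for all $L$. Let $F,F'$ be $M$-regular and let the cell $p$ be steady for $F'$. Suppose that $d(Fp_j,F'p_j)\leq cL$ for $j=\pm L$, on every line through $p$ that is steady for $F'$. Then $d(Fp,F'p)\leq D$.
\end{proposition}

\begin{proof}
We take the sign to be $+$. For the other sign, exchange $\xi$ with $\eta$ and replace $\sigma$ by $-\sigma$. Primes refer to $F'$, and constants $C$ depend on $b,M,c,\rho$. After applying an isometry to both images we may assume that $\sigma'_0=0$.

Consider a line through $p$ that is steady for $F'$. By (R1) and \eqref{e:coord}, for $0\leq j<L$,
\begin{equation}\label{e:step}
|\xi_{j+1}-\xi_j|\leq(j+2)^Cb^{-\sigma_j},\qquad|\eta_{j+1}-\eta_j|\leq(j+2)^Cb^{\sigma_j},
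\end{equation}
and likewise for $F'$. Sum \eqref{e:step} for $F'$, using $\sigma'_j\geq4cj-\rho$, and compare the two maps at time $L$. This gives
\begin{equation}\label{e:end}
\sigma_L\geq3cL-\rho,\qquad|\xi_L-\xi'_i|\leq Cb^{-3ci}\quad(0\leq i\leq L).
\end{equation}
Let $D_0$ be large. Say that the line \emph{lags} if $\sigma_j<2cj-D_0$ for some $0\leq j\leq L$. We claim that
\begin{equation}\label{e:lag}
\P[\text{the line is steady for $F'$ and lags}]\leq1/20.
\end{equation}

On this event let $i$ minimize $\sigma_i-2ci$, and put $\ell=\lfloor c(i+D_0)/(4M)\rfloor$. Up to time $i+\ell$ the additive error in (R1) is $O(\log\ell)$. So for $i\leq j\leq\min(i+\ell,L)$,
\begin{equation}\label{e:low}
\sigma_j\leq2ci-D_0+c(i+D_0)/2<3ci-\rho.
\end{equation}
By \eqref{e:end} this forces $i+\ell<L$. Lemma \ref{l:diff} applies to $s_k=\sigma_{i+k}-\sigma_i$. It gives $i\leq j_1<j_2\leq i+\ell$ with $t=j_2-j_1\geq\theta\ell$, such that $\sigma_j\leq\sigma_{j_2}+t/2$ on $[j_1,j_2]$ and $\sigma_j\geq\sigma_{j_2}+c(j-j_2)$ on $[j_2,L]$.

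Sum the first bound of \eqref{e:step} over $[j_2,L)$ and use \eqref{e:end} and \eqref{e:low}. Sum the second bound over $[j_1,j_2)$. We obtain
\[
|\xi_{j_2}-\xi'_i|\leq\ell^Cb^{-\sigma_{j_2}},\qquad|\eta_{j_2}-\eta_{j_1}|\leq\ell^Cb^{\sigma_{j_2}+t/2},\qquad|\sigma_{j_2}-\sigma_{j_1}|\leq C\ell.
\]
Now fix $i,j_1,j_2$ and condition on $p_0,\dots,p_{j_1}$. This determines $\xi'_i$, $\eta_{j_1}$ and $\sigma_{j_1}$, so the three inequalities confine $F(p_{j_2})$ to $\ell^Cb^{t/2}$ cells. Since $r(p_{j_2})\leq C\log\ell$, (R2) confines $p_{j_2}$ to $\ell^Cb^{t/2}$ of its $b^t$ equally likely values. Summing over $i,j_1,j_2$, the probability in \eqref{e:lag} is at most $\sum_{i\geq0}\ell^Cb^{-\theta\ell/2}$. This tends to $0$ as $D_0\to\infty$, which proves \eqref{e:lag}.

If a steady line does not lag, then $\sigma_0\geq-D_0$, and \eqref{e:step} and \eqref{e:end} give $|\xi_0-\xi'_0|\leq Cb^{D_0}$. The same argument applies to the backward half of the line, with $\xi$ and $\eta$ exchanged and $\sigma$ replaced by $-\sigma$. Outside probability $1/20$ it gives $\sigma_0\leq D_0$ and $|\eta_0-\eta'_0|\leq Cb^{D_0}$. Steady lines have probability at least $1/5$, so some line gives all four bounds. Together they bound $d(Fp,F'p)$.
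\end{proof}

\subsection{Proof of Theorem \ref{t:no}(a)}

Suppose that $F$ is $M$-regular with values in $\cy$. Take $c$, $\rho$ and the sign from Lemma \ref{l:steady}, and $D$ from Proposition \ref{p:pin}. Let $L$ be large and put $s=\lfloor cL/(9M)\rfloor$, so that $\rho+\log(1+L)\leq s$. Constants below do not depend on $L$ or $n$.

The steps of lines make $Q_n$ a connected graph. Choose a maximal set $V\subseteq Q_n$ whose mutual distances in this graph exceed $s$. For $n\geq s$, a ball of radius $\lfloor s/2\rfloor$ has at least $b^{\lfloor s/2\rfloor}$ cells, so $|V|\leq b^{-\lfloor s/2\rfloor}|Q_n|$. Following a spanning tree, order $V$ so that consecutive distances add up to at most $2(2s+1)|V|$.

The \emph{record} of an $M$-regular map lists the cells containing the images of those $v\in V$ with $r(v)\leq2s$. By (R1), the first entry is within $Cn$ of $o$, and consecutive entries are at distances adding up to at most $Cs|V|$. So there are at most $\exp(Cn+Cs|V|)$ records. Also by (R1), two maps with the same record are within $8Ms+1\leq cL$ of each other at every cell of $Q_n$ with $r\leq s$.

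Consider the records of those $M$-regular maps that have at least $|Q_n|/5$ steady cells in $Q_n$ with depth in $[L,n-L]$. For each such record choose one such map $F'$, and let $A$ be the image of these steady cells under $F'$. Let $\cf_n$ be the family of the sets $A$. It depends only on $\X$ and the parameters. Steady cells have $r\leq\rho$, so (R2) gives $N(A)\geq|Q_n|/C$. For $L$ large, $\cf_n$ satisfies the hypotheses of Lemma \ref{l:holes}.

By Lemma \ref{l:steady}, the record of $F$ is among those considered for infinitely many $n$. By Proposition \ref{p:pin}, the corresponding set $A$ lies within distance $D$ of the image of $F$. This contradicts Lemma \ref{l:holes}.\qed

\section{Estimates for Hyperbolic Spaces}\label{s:hyp}

Let $H$ be a Cayley graph of a hyperbolic group, or $\HH^n$. Write $(x|y)_z$ for the Gromov product, extended to the boundary $\partial H$. We use two standard facts; see \cite[III.H]{BH}. First, a geodesic lies within $C\log(2+\ell)$ of any path of length $\ell$ with the same endpoints. Second, for some $\epsilon>0$ and all chains $x_0,\dots,x_k$, we have $e^{-\epsilon(x_0|x_k)_z}\leq C\sum_ie^{-\epsilon(x_i|x_{i+1})_z}$. We also use that, for $z,w\in H$ and $\zeta\in\partial H$,
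\begin{equation}\label{e:gromov}
d(z,w)\leq(\zeta|w)_z+(\zeta|z)_w+C.
\end{equation}

\begin{lemma}\label{l:escape}
For each $K\geq1$ there is $K'$ such that the following holds for all $\rho\geq1$. Let $z_0\in H$ be fixed, let $z_1,z_2,\ldots$ be random, and let $E$ be an event. Suppose that on $E$ we have $d(z_i,z_j)\leq K(j-i+\rho+\log(1+j))$ for all $i\leq j$, and that
\[
\P[E,\ d(z_j,w)\leq1]\leq e^{K\rho-j/K}\qquad\text{for all }j\text{ and }w\in H.
\]
Then almost surely on $E$ we have $\liminf d(z_0,z_j)/j>0$, and $z_j$ converges to some $\zeta\in\partial H$. Moreover $\P[E,\ (\zeta|w)_{z_0}>K'\rho]\leq1/10$ for every $w\in H$.
\end{lemma}

\begin{proof}
Products are based at $z_0$, and constants depend only on $H$ and $K$. For $t\geq1$,
\begin{equation}\label{e:spread}
\P[E,\ d(z_j,w)\leq t]\leq e^{C(\rho+t)-j/K}.
\end{equation}
Hence, for a small $\kappa>0$, almost surely on $E$ we have $d(z_0,z_j)\geq\kappa j$ for all large $j$. Outside an event of probability $1/20$ this holds for all $j\geq C\rho$. In either range $(z_j|z_{j+1})\geq\kappa j/2$. So $z_j$ converges to a boundary point $\zeta$, and $(z_j|\zeta)\geq\kappa j/2-C$ in that range.

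Put $D=K'\rho$ and $k=\lceil4D/\kappa\rceil$. Suppose that $(\zeta|w)>D$ and that the exceptional event does not occur. Then $(z_k|w)\geq D-C$. So the point $w'$ at distance $D/2$ from $z_0$ on a fixed geodesic $[z_0,w]$ is within $C$ of $[z_0,z_k]$. It is therefore within $C(\rho+\log D)$ of some $z_j$. For $K'$ large this requires $j\geq D/(10K)$. By \eqref{e:spread}, the probability that there is such a $j$ is at most
\[
\sum_{j\geq D/(10K)}e^{C(\rho+\log D)-j/K}.
\]
This is less than $1/20$ for all $\rho\geq1$ if $K'$ is large.
\end{proof}

We apply the lemma to images of a random ray $p=p_0,p_1,\ldots$ in a tree, with
\[
E=\{r(p_j)\leq\rho+\log(1+j)\text{ for all }j\}.
\]
Given $\X$, call $p$ {\bf $\rho$-typical} if $E$ has probability at least $9/10$. In that case $r(p)\leq\rho$. By \eqref{e:r} and Markov's inequality,
\begin{equation}\label{e:typical}
\P[p\text{ is not $\rho$-typical}]\leq C\exp(-e^{c\rho}/2).
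\end{equation}

\subsection{Proof of Theorem \ref{t:no}(b)}

Here $\cs=H\times\Z$ with the $\ell^1$ metric. Choose generators of $H$ that include a basis of a free subgroup of rank two. Then $H$ contains a binary tree rooted at the identity $e$. Let $F=(f,u)$ be $M$-regular with values in $\cy$. Constants may depend on $M$, but not on $\rho$.

{\bf Step 1: Lines are mapped near lines.} For $x$ in the tree, let $x_j$ be a uniform descending ray from $x$. Take $p_j=(x_j,t)$ and $z_j=f(p_j)$. On $E$, the integer $u(p_j)$ is within $C(j+\rho)$ of $u(p_0)$. So by (R2), the event that $E$ holds and $d(z_j,w)\leq1$ confines $x_j$ to $e^{C\rho}(1+j)^C$ of its $2^j$ values. Thus Lemma \ref{l:escape} applies.

Suppose that $(x,t)$ and $(x,t')$ are both $\rho$-typical, and use the same ray for the two. When both events $E$ occur, the two image sequences are at distance $O(\log j)$, and so they have the same limit. By Lemma \ref{l:escape} and \eqref{e:gromov}, $d(f(x,t),f(x,t'))\leq C\rho$. Hence there are vertices $f_0(x)\in H$ with
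\begin{equation}\label{e:fibre}
d(f(x,t),f_0(x))\leq C\rho\qquad\text{whenever $(x,t)$ is $\rho$-typical.}
\end{equation}

{\bf Step 2: Many lines pass a common level.} Put $L=\lceil e^{\rho^2}\rceil$, $s=\lceil e^{\rho^3}\rceil$ and $S_k=[ks,(k+1)s)\cap\Z$. Call $(x,k)$ \emph{clean} if $(x,t)$ is $\rho$-typical for all $t\in S_k$. Call $k$ \emph{useful} if $(e,k)$ is clean and $(x,k)$ is clean for at least half of the $2^L$ vertices $x$ of depth $L$.

By \eqref{e:typical}, the probability that $k$ is not useful is at most $Cs\exp(-e^{c\rho}/2)$, which is summable over integers $\rho$. By Fatou's lemma, almost every $\X$ has the following property for all large $\rho$: for infinitely many $n$, at least half of the $k\in[0,n)$ are useful.

Let $k$ be useful. By \eqref{e:fibre} and (R2), the function $u(e,\cdot)$ takes each value at most $e^{C\rho}$ times on $S_k$. Its increments there are at most $3M\rho$. So for large $\rho$ it takes a value $u_k$ at distance at least $M(L+2\rho)$ from both its maximum and its minimum on $S_k$.

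Now let $x$ have depth $L$, with $(x,k)$ clean. On $S_k$, the function $u(x,\cdot)$ is within $M(L+2\rho)$ of $u(e,\cdot)$ and has increments at most $3M\rho$. It therefore comes within $3M\rho$ of $u_k$. By \eqref{e:fibre}, the point $(f_0(x),u_k)$ is within $D=C\rho$ of $F(x,t)$ for some $t\in S_k$.

{\bf Step 3: Counting.} Let $A$ be the set of the points $(f_0(x),u_k)$ just found, with $k<n$ useful. It lies within $D$ of $\cy$. By (R2), for infinitely many $n$ we have $N(A)\geq n2^Le^{-C\rho}$.

Treat the restriction of $f_0$ to depth $L$ as a parameter. Then $A$ is determined by $\X$ and the sequence $(u_k)$. By (R1), for large $n$ the first term and the total variation of this sequence are at most $Csn$ in size. So there are at most $(Cs)^n$ possible sets $A$. For large $\rho$,
\[
\log(Cs)\leq\tfrac12\exp(-e^{C\rho})\,2^Le^{-C\rho},
\]
and this contradicts Lemma \ref{l:holes}.\qed

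\subsection{Proof of Theorem \ref{t:no}(c)}

Here $\cs=\HH^{k+1}$ with $k\geq2$. For a dyadic cube $I\subseteq[0,1)^k$ of depth $j$ and centre $c_I$, let $p_I=(c_I,2^{-j})$ in the upper half-space. A uniform point $x\in I$ determines a random ray of subcubes. Let $F$ be $M$-regular with values in $\cy$, and write $z_I=F(p_I)$ and $r_I=r(p_I)$.

By (R1) and (R2), Lemma \ref{l:escape} applies to the images of these rays. By \eqref{e:r}, for almost every $\X$, almost every ray satisfies $E$ for some $\rho$. So the limit $\xi(x)\in\partial\HH^{k+1}$ exists for almost every $x\in[0,1)^k$. The last assertion of Lemma \ref{l:escape}, with $w$ close to a given boundary point, shows that $\xi$ is not almost everywhere constant.

\begin{lemma}\label{l:sobolev}
For almost every $\X$ and every such $F$, the map $\xi$, with values in the unit sphere, belongs to the Sobolev space $W^{1,3/2}((0,1)^k)$.
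\end{lemma}

\begin{proof}
Use the ball model centred at $o$ for the target, and put $\omega_I=e^{-d(o,z_I)}$. If $I,I'$ are adjacent cubes of the same depth, then (R1) gives the Euclidean bound
\[
|z_I-z_{I'}|\leq e^{Cr_I}\omega_I.
\]
For large $J$, the cubes of depth at most $J$ are mapped into $B(o,CJ)$. By (R2), if $C_1$ is large, the sum of $e^{-C_1r_I}$ over the cubes mapped into any one unit ball is bounded. The sphere of radius $t$ has area $O(e^{kt})$. Hence
\[
\sum_{j\leq J}\ \sum_{I\text{ of depth }j}\omega_I^k\,e^{-C_1r_I}\leq CJ.
\]
In other words, $(2^j\omega_I)^ke^{-C_1r_I}$ has bounded mean when $j\leq J$ is uniform and $I$ is a uniform cube of depth $j$. By \eqref{e:r} and Fatou's lemma, almost surely, for every integer $C_2$ the mean of $e^{C_2r_I}$ is bounded along a sequence $J\to\infty$. Since $3/2<k$, H\"older's inequality shows that $(2^j\omega_Ie^{Cr_I})^{3/2}$ has bounded mean along such a sequence.

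Let $\xi_j$ be the step function equal to $z_I$ on each cube $I$ of depth $j$. For infinitely many $j$, the difference quotients of $\xi_j$ with step $2^{-j}$ are thus bounded in $L^{3/2}$. Since $\xi_j\to\xi$ boundedly and almost everywhere, the lemma follows by weak compactness.
\end{proof}

As $\xi$ is not constant, its derivative is nonzero on a set of positive measure. A Sobolev map agrees with a $C^1$ map, together with its derivative, outside a set of arbitrarily small measure \cite[\S6.6]{EG}. Return to half-space coordinates in the target. We obtain a set $Z\subseteq[0,1)^k$, a $C^1$ map $g:\R^k\to\R^k$ and an integer $a$ such that
\[
|Z|\geq1/a,\qquad\xi=g\ \text{ and }\ \|Dg\|\geq1/a\ \text{ on }Z,\qquad|g|,\|Dg\|\leq a\ \text{ on }[0,1]^k.
\]
By \eqref{e:typical} and Fatou's lemma, for almost every $\X$ we can choose $\rho$ so that, for infinitely many $j$, the cubes of depth $j$ that are not $\rho$-typical have total measure at most $1/(4a)$.

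Let $j$ be large, and let $I$ be a $\rho$-typical cube of depth $j$ with $|I\cap Z|\geq\frac9{10}|I|$. Put $w_I=(g(c_I),2^{-j})$. We claim that
\begin{equation}\label{e:pinned}
d(z_I,w_I)\leq D_1,\qquad\text{where $D_1$ depends only on $k,M,\rho,a$.}
\end{equation}
The points $\zeta\in g(I)$ with $(\zeta|z_I)_{w_I}>t$ form a set of Euclidean diameter at most $C_ae^{-t}2^{-j}$. Since $Dg$ is uniformly continuous, $g$ expands distances in some fixed direction by a factor at least $1/(2a)$ on $I$. So for $t$ large in terms of $a$, a uniform $x\in I$ has $(\xi(x)|z_I)_{w_I}\leq t$ with probability at least $8/10$. By Lemma \ref{l:escape}, it has $(\xi(x)|w_I)_{z_I}\leq K'\rho$ with probability at least $8/10$. Now \eqref{e:gromov} gives \eqref{e:pinned}.

It remains to count. Let $\epsilon$ be a small rational and $L$ a large integer. Choose a finite union $Z'$ of dyadic cubes with $|Z\triangle Z'|\leq\epsilon$, and treat it as a parameter. Let $\mathcal I_j$ be the set of $\rho$-typical cubes $I\subseteq Z'$ of depth $j$ with $|I\cap Z|\geq\frac9{10}|I|$. The last condition excludes at most $10\epsilon2^{kj}$ cubes. So, given $\X$, there are at most $\exp(C\sqrt\epsilon\,2^{kj})$ possibilities for $\mathcal I_j$. Moreover $|\mathcal I_j|\geq2^{kj}/(2a)$ for infinitely many $j$.

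Round the values of $g$ on the grid of spacing $2^{L-j}$ to points of $2^{-j}\Z^k$, and interpolate multilinearly to obtain $\tilde g$. Since $g$ is $C^1$, for large $j$ we have $|g-\tilde g|\leq k2^{-j}$. Since $|g|,\|Dg\|\leq a$, for large $j$ there are at most $\exp(C_aL2^{k(j-L)})$ possibilities for $\tilde g$.

By \eqref{e:pinned}, the set $A=\{(\tilde g(c_I),2^{-j}):I\in\mathcal I_j\}$ lies within $D=D_1+k$ of $\cy$. By (R2), for infinitely many $j$ we have $N(A)\geq c'2^{kj}$. Neither $D$ nor $c'$ depends on $\epsilon$ or $L$. Choose $\epsilon$ and $L$ so that
\[
C\sqrt\epsilon+C_aL2^{-kL}\leq\delta(D)c'/2.
\]
This contradicts Lemma \ref{l:holes}, and completes the proof of Theorem \ref{t:no}.\qed

\end{document}
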